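\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,cite}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ath}{\operatorname{artanh}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\vt}{\vartheta}

\begin{document}
\title{The spectral gap of the totally asymmetric exclusion process\\ with open boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the spectral gap of the totally asymmetric simple exclusion process on $L$ sites
with entry and exit rates $0<\alpha,\beta\le1$. First, we construct eigenvectors from a single factorised weight. Then we prove that, for every
$L$, $\alpha$ and $\beta$, the gap is given by the unique root of one explicit real equation.
Its expansion at large $L$ proves the dynamical phase diagram predicted by de Gier and Essler,
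including the transition inside the low- and high-density phases, the $L^{-2}$ law on the coexistence
line and the $L^{-3/2}$ law in the maximal current phase. We also find the asymptotics on all the
transition lines.
\end{abstract}

\section{Introduction}

The totally asymmetric simple exclusion process (TASEP) between two reservoirs is the basic model of
boundary-induced phase transitions \cite{Krug}. Its stationary state has been known exactly since
1993 \cite{DEHP,SD}, and has a low-density, a high-density and a maximal current phase. The rate at
which this state is approached is the spectral gap of the generator.

De Gier and Essler \cite{dGE05,dGE06} computed the gap by the Bethe ansatz. They predicted a positive
limit in the low- and high-density phases, decay as $L^{-2}$ on the line between them, and decay as
$3.578\,L^{-3/2}$ in the maximal current phase. They also found a dynamical transition, which has no
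counterpart in the stationary phase diagram and beyond which the domain wall approximation \cite{DS}
fails. It was later observed numerically \cite{PBE}. Cramp\'e and Nepomechie \cite{CN} conjectured a
simpler set of Bethe equations (see also \cite{LP}), and Godreau and Prolhac \cite{GP20,GP21} derived
closed expressions for the gaps in the maximal current phase and at its edge. These derivations are
not rigorous. In particular, the solution which gives the gap is singled out from exponentially many
others on numerical evidence. Rigorous work has concentrated on mixing times \cite{Sch,SS,ES}, which
do not determine the gap. To our knowledge, the predicted formulas have not been proved.

In this paper we prove them, by first finding the gap exactly at every finite size. In the
work of Kolyaskin and Mangazeev \cite{KM}, a triangular stochastic boundary needs no new
building block, because the recurrences it imposes are solved by the factorised bulk weight at special
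arguments. Both boundaries of the TASEP are triangular. Our construction has a similar
feature: we obtain both boundary conditions by freezing one argument of the
bulk two-body factor. This gives eigenvectors for the Bethe equations of \cite{CN}, whose absence was
pointed out in \cite{Pro}.

To select the right solution we use monotonicity. It forces the slowest mode to be real and simple,
so this mode never meets another eigenvalue when the rates vary. It is then enough to recognise it
for very small rates, and no completeness of the Bethe ansatz is needed.

Section~\ref{s2} defines the model and proves that the slowest mode is simple. In Section~\ref{s3} we
construct the eigenvectors, and in Section~\ref{s4} we study the curve on which the relevant Bethe
root lies. The main results are in Sections~\ref{s5}--\ref{s7}: the exact formula
\eqref{G}--\eqref{gap} and the asymptotic formulas \eqref{LD} and \eqref{MC}. The Conclusion lists
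what remains open. The Appendices contain one elementary estimate and an example.

\section{Triangular boundaries and the slowest mode}\label{s2}

Let $L\ge1$ and $0<\alpha,\beta\le1$. A configuration is a list $X=(x_1,\dots,x_n)$ of occupied sites,
with $L\ge x_1>\dots>x_n\ge1$ and $0\le n\le L$. The generator acts on functions by
\begin{equation}\label{M}
\begin{aligned}
(Mf)(X)={}&\alpha\,\mathbf 1_{1\notin X}\,[f(X,1)-f(X)]
+\sum_{i:\ x_i<L,\ x_i+1\notin X}[f(X+e_i)-f(X)]\\
&+\beta\,\mathbf 1_{L\in X}\,[f(x_2,\dots,x_n)-f(X)],
\end{aligned}
\end{equation}
where $e_i$ is the $i$-th unit vector. In Sklyanin's formalism \cite{Skl}, the boundary terms of $M^t$
are $-\frac12\bar K'(1)$ and $\frac12K'(1)$, where
\begin{equation}
\bar K(x)=\begin{pmatrix}\frac{x(1-\alpha+\alpha x)}{\alpha+(1-\alpha)x}&0\\[4pt]
\frac{\alpha(1-x^2)}{\alpha+(1-\alpha)x}&1\end{pmatrix},\qquad
K(x)=\begin{pmatrix}1&\frac{\beta(x^2-1)}{x(1-\beta+\beta x)}\\[4pt]
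0&\frac{\beta+(1-\beta)x}{x(1-\beta+\beta x)}\end{pmatrix}
\end{equation}
are the triangular solutions of \cite{KM} of lowest rank and spin, reparametrised. The proofs below
work directly with \eqref{M}.

The chain is irreducible, so $0$ is a simple eigenvalue of $M$. The spectral gap is
\begin{equation}
\Delta_L(\alpha,\beta)=\min\{-\re\lambda:\ \lambda\ne0\text{ is an eigenvalue of }M\}.
\end{equation}
The non-zero eigenvalues are those of $M$ on the space $V$ of real functions modulo constants. Hence
$\Delta_L$ is continuous in $(\alpha,\beta)$. We claim the following property.
\begin{itemize}
\item \emph{Simplicity. The number $-\Delta_L$ is an algebraically simple eigenvalue of $M$, and all
other non-zero eigenvalues have smaller real part.}
\end{itemize}
The proof uses increasing functions, a standard tool for monotone chains \cite{KK,Wil}. We need the
Perron--Frobenius theorem for cones \cite{Van}. Let $\mathcal K$ be a closed, convex, pointed cone with
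non-empty interior in a finite-dimensional space. If a linear map sends $\mathcal K\setminus\{0\}$
into the interior of $\mathcal K$, then its spectral radius is an algebraically simple eigenvalue, and
all its other eigenvalues have smaller modulus.

Order configurations by inclusion, and let $\mathcal K\subset V$ be the cone of increasing functions.
Its interior consists of the strictly increasing ones. A pair $X\subset X'$ which differs at one site
is a word in $0,1,*$ with a single $*$. Run both configurations with the same Poisson clocks. The bulk
moves are then
\begin{equation}
10\to01,\qquad 1{*}\to{*}1,\qquad {*}0\to0{*}.
\end{equation}
The two configurations merge when a boundary clock rings at the site of $*$. They always stay
ordered, so for increasing $f$
\begin{equation}\label{couple}
(e^{M}f)(X')-(e^{M}f)(X)=\mathbb E\,[f(X'_1)-f(X_1)]\ge0,
\end{equation}
where $X_1,X_1'$ are the configurations at time $1$.

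Every word can be reached from every other one. Indeed, if $*$ is at site $k$, we can keep it there,
fill the sites on its left and empty those on its right. This gives $W_k=1^{k-1}{*}\,0^{L-k}$. From
$W_k$ the letter $*$ can move to either neighbouring site, so all the $W_k$ communicate. Finally, a word
with $k-1$ letters $1$ is reached from $W_k$ by bulk moves, as one sees by sorting the word and
reversing the steps.

A non-constant increasing $f$ has a positive increment on some word. Therefore \eqref{couple} is
strictly positive for all pairs, and the theorem applies to $e^M$. Thus $M$ has exactly one eigenvalue
of maximal real part on $V$, counted with multiplicity. It is real because $M$ is real, and the claim
follows.

\section{Factorised eigenvectors}\label{s3}

Throughout the paper we put
\begin{equation}
a=2\alpha-1,\qquad b=2\beta-1,\qquad P_C(s)=(1-s)^L(a^2-s)(b^2-s)-Cs .
\end{equation}
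Suppose that a number $C$ and a polynomial $Q(y)=\prod_{j=1}^{L+2}(y+\eta_j)$ satisfy
\begin{gather}
Q(y)\,Q(-y)=P_C(y^2),\qquad Q(0)=ab,\label{B1}\\
Q(1)=2^L(1+a)(1+b).\label{B2}
\end{gather}
These are the Bethe equations of \cite{CN}, written in a different variable. We show that
\begin{equation}\label{E}
E(Q)=\tfrac14\Big(\sum_j\eta_j-L-a-b\Big)
\end{equation}
\emph{is an eigenvalue of $M$ when $0<|b|<1$}. The values $b=0,1$ will be reached by continuity.

Let us introduce
\begin{equation}
z(y)=\frac{1+y}2,\qquad w(y)=\frac{y+1}{y-1},\qquad
H(y)=\frac{Q(y)}{(1+a)\,y\,(y+b)\,(1+y)^{L+1}} .
\end{equation}
Let $\mathcal C_i$ consist of four positively oriented circles of radius $\varepsilon_i$ around $\pm1$
and $\pm b$. The radii satisfy $\varepsilon_1<\varepsilon_2<\cdots$, and are so small that the four
discs are disjoint and do not contain $0$. We set $f(\varnothing)=1$ and, for arbitrary integers $x_i$,
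\begin{equation}\label{f}
f(x_1,\dots,x_n)=\oint_{\mathcal C_1}\frac{dy_1}{2\pi\ii}\cdots\oint_{\mathcal C_n}\frac{dy_n}{2\pi\ii}\;
\prod_{i<j}\frac{y_j-y_i}{y_j+y_i}\;\prod_{i=1}^n z(y_i)^{x_i}\,w(y_i)^{i}\,H(y_i).
\end{equation}
The two-body factor is that of Schur's $Q$-functions \cite{Mac}. Related expressions occur for their
$K$-theoretic analogues \cite{Iwao} and for the TASEP on the half-line \cite{Zh,dGMRW}. The function
\eqref{f} has three properties.
\begin{itemize}
\item Entry relations
\begin{equation}\label{entry}
f(X,0)=f(X),\qquad \alpha\,[f(X,1)-f(X)]+\sum_{i=1}^n[f(X+e_i)-f(X)]=E(Q)f(X).
\end{equation}
\end{itemize}
To prove them, we integrate over the last variable $y$ in $f(X,x)$. The factors which depend on it are
\[
z(y)^x\,w(y)^{n+1}H(y)\prod_{i=1}^n\frac{y-y_i}{y+y_i}.
\]
All their finite poles except $y=0$ lie inside $\mathcal C_{n+1}$. So the integral is the coefficient
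of $1/y$ at infinity minus the residue at $0$. Since $Q(0)=ab$, this residue is $-2^{-x}a/(1+a)$. For
$x=0$ the integral is $1/(1+a)+a/(1+a)=1$. For $x=1$ it is
\[
\frac{1}{2(1+a)}\Big(2n+2+\sum_j\eta_j-b-L-2\sum_{i}y_i+a\Big)
=1+\frac1\alpha\Big(E(Q)-\sum_{i}[z(y_i)-1]\Big).
\]
Multiplication by $z(y_i)$ raises $x_i$ by one, and we obtain \eqref{entry}.
\begin{itemize}
\item Exit relation
\begin{equation}\label{exit}
f(L+1,X')-f(L,X')=\beta\,[f(X')-f(L,X')].
\end{equation}
\end{itemize}
In $f(L+1,X')-(1-\beta)f(L,X')$ the one-body factor of the first variable is
\[
z^L(z-1+\beta)\,wH=\frac{Q(y_1)}{2^{L+1}(1+a)\,y_1(y_1-1)} .
\]
The only pole inside $\mathcal C_1$ is $y_1=1$, where this factor has residue $\beta$ by \eqref{B2}. At
this point the two-body factors containing $y_1$ become $1/w(y_j)$. They lower the label of every
remaining particle by one, so the result is $\beta f(X')$.
\begin{itemize}
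\item Exclusion relation
\begin{equation}\label{excl}
f(\dots,x,x,\dots)=f(\dots,x,x-1,\dots),\qquad 1\le x\le L .
\end{equation}
\end{itemize}
Let the displayed entries have labels $i$ and $i+1$. Since $(z-1)w=z$, the integrand for the difference
of the two sides is antisymmetric in $y_i$ and $y_{i+1}$. Exchanging the order of their contours
therefore changes the sign of the integral. The only pole crossed in this exchange is $y_{i+1}=-y_i$,
so the difference equals half of the contribution of this pole. There $w(y_i)w(-y_i)=1$, and the
two-body factors linking the pair to each other variable cancel. The integral over $y=y_i$ separates
and is proportional to
\[
-(1+a)^2\oint_{\mathcal C_i}y\,(1-y^2)^xH(y)H(-y)\,dy
=\oint_{\mathcal C_i}\left[\frac{(1-y^2)^{x-1}(a^2-y^2)}{y}
-\frac{C\,y}{(b^2-y^2)(1-y^2)^{L+1-x}}\right]dy,
\]
where we used \eqref{B1}. The first term has no poles inside the contour. The second has no poles
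outside it and is $O(y^{-3})$ at infinity. Both integrals vanish, which proves \eqref{excl}.

Now let $X$ be a configuration and consider the second relation in \eqref{entry}. By \eqref{excl}, the
terms of blocked particles vanish. If $x_n=1$, then $f(X,1)=f(X,0)=f(X)$, so the entry term vanishes
too. If $x_1=L$, then \eqref{exit} turns the term $i=1$ into the exit term of \eqref{M}. Hence
$Mf=E(Q)f$, and $f\neq0$ because $f(\varnothing)=1$.

\section{An arc of Bethe roots}\label{s4}

The non-zero roots of $P_C$ solve $\psi(s)=C$, where
\begin{equation}
\psi(s)=\frac{(1-s)^L(s-a^2)(s-b^2)}{s}.
\end{equation}
For $\im s>0$ we define the angles $\varphi=-\arg(1-s)$ and $\delta_c=\arg(s-c^2)$, $c\in\{0,a,b\}$,
which all lie in $(0,\pi)$. We also set
\begin{equation}\label{Gamma}
\Theta(s)=\delta_a+\delta_b-\delta_0-L\varphi,\qquad \Gamma=\{s:\ \im s>0,\ \Theta(s)=0\}.
\end{equation}
The function $\Theta$ is a branch of $\arg\psi$. Thus $\psi>0$ on $\Gamma$, and
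$\Theta\in2\pi\mathbb Z$ wherever $\psi>0$. Since $\delta_0\le\delta_a,\delta_b$, on $\Gamma$ we have
\begin{equation}\label{phib}
\max(\delta_a,\delta_b)\le L\varphi<2\pi .
\end{equation}
We shall use the notation
\begin{equation}
p=\sqrt s=\tanh(\vt+\ii\kappa),\qquad \vt>0,\quad 0<\kappa<\tfrac\pi2,\qquad m=\max(a^2,b^2),
\end{equation}
so that $e^{2\vt}=|1+p|/|1-p|$. The aim of this section is the following statement.

\medskip
\emph{The set $\Gamma$ is a single analytic arc on which $\psi'\ne0$. It is parametrised by
$C=\psi(s)\in(C_*,\infty)$, and $\vt$ decreases strictly to $0$ as $C$ increases. As $C\to C_*$, the
point $s$ tends to a limit $s_*\in[m,1]$, and $s_*>m$ if $m<1$.}
\medskip

First we prove that on $\Gamma$
\begin{equation}\label{key}
\frac{1-a^2}{|s-a^2|}+\frac{1-b^2}{|s-b^2|}-\frac1{|s|}<L+1 .
\end{equation}
Put $\tau_c=\delta_c+\varphi$. The law of sines in the triangle with vertices $c^2$, $1$, $s$ gives
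$(1-c^2)/|s-c^2|=\sin\tau_c/\sin\varphi$. We have $\varphi<\tau_0\le\tau_a,\tau_b\le\pi$, and
$\tau_a+\tau_b-\tau_0=(L+1)\varphi$ on $\Gamma$. As $\sin\tau/\tau$ decreases on $(0,\pi]$,
\[
\sin\tau_a+\sin\tau_b-\sin\tau_0\le\frac{\sin\tau_0}{\tau_0}\,(L+1)\varphi<(L+1)\sin\varphi ,
\]
which is \eqref{key}.

Next, differentiation with respect to $\theta=\vt+\ii\kappa$ gives
\begin{equation}
\frac{d\log\psi}{d\theta}=-2D,\qquad
D=p\left[L+1+\frac1s+\frac{1-a^2}{a^2-s}+\frac{1-b^2}{b^2-s}\right].
\end{equation}
Here $\re(p/s)=\re p/|s|$ and
\[
\re\frac{p}{c^2-s}=\frac{(c^2-|s|)\re p}{|s-c^2|^2}\ge-\frac{\re p}{|s-c^2|}.
\]
So \eqref{key} implies $\re D>0$ on $\Gamma$. Consequently $\Gamma$ is a smooth curve, $C$ is strictly
monotone along each of its components, and
\begin{equation}
\frac{d\vt}{d\log C}=-\re\frac1{2D}<0 .
\end{equation}

It remains to find the components. Each is an open arc whose ends leave all compact subsets of the
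upper half-plane. At each end $C$ has a limit in $[0,\infty]$. The fibres of $\psi$ are finite, so $s$
also has a limit $x\in\mathbb R\cup\{\infty\}$. A limit $x<m$ contradicts \eqref{phib}, because then
$\varphi\to0$ and $\max(\delta_a,\delta_b)\to\pi$. A finite limit $x>1$ would give $\Theta\to-L\pi$.
Hence $x\in[m,1]$ or $x=\infty$.

A finite end is always the end with the smaller value of $C$. This is clear if $\psi(x)=0$. Otherwise
$m<x<1$, and $\psi'(x)=0$ because $\psi$ is real at non-real points arbitrarily close to $x$. On $(m,1)$
\[
(\log\psi)''=-\frac{L}{(1-s)^2}-\frac1{(s-a^2)^2}-\frac1{(s-b^2)^2}+\frac1{s^2}<0 .
\]
So $x$ is a non-degenerate maximum of $\psi$ along the real axis, and the real values of $\psi$ at
nearby non-real points exceed $\psi(x)$.

Thus every component runs from a point of $[m,1]$ to infinity, where $C\to\infty$. For large $s$ we
have $\psi\sim-(-s)^{L+1}$ and $\Theta=\pi-(L+1)\varphi+o(1)$. Of the $L+1$ large roots of $\psi=C$,
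exactly one has $\varphi\to\pi/(L+1)$, and so exactly one lies on $\Gamma$. Therefore $\Gamma$ has
exactly one component. Finally, if $m<1$, then \eqref{key} keeps $s$ away from $m$. This completes the
proof.

\section{The gap at finite size}\label{s5}

For $C>C_*$ let $s=p^2$ be the point of $\Gamma$ with $\psi(s)=C$. If $ab<0$, let $\varrho$ be the
solution of
\begin{equation}\label{rho}
\psi(\varrho^2)=C,\qquad 0<\varrho<\min(|a|,|b|).
\end{equation}
It is unique and decreases with $C$, because $\psi(\varrho^2)$ decreases from $+\infty$ to $0$ on this
interval. If $ab\ge0$, we put $\varrho=0$. Then $\varrho$ is continuous in $(a,b,C)$. We write
$c^-=\max(-c,0)$ and define
\begin{equation}
\begin{gathered}
\omega(\xi)=\frac{\xi^2}{(1+\xi^2)^L(a^2+\xi^2)(b^2+\xi^2)},\\
I_0=\frac1\pi\int_0^\infty\log(1+C\omega)\,d\xi,\qquad
I_1=\frac1\pi\int_0^\infty\frac{\log(1+C\omega)}{1+\xi^2}\,d\xi .
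\end{gathered}
\end{equation}
Our first main result is the following.

\medskip
\emph{For all $L\ge1$ and $0<\alpha,\beta\le1$, the function
\begin{equation}\label{G}
G(C)=I_1+2\ath a^-+2\ath b^--4\vt-2\ath\varrho
\end{equation}
is strictly increasing on $(C_*,\infty)$ and has exactly one zero. At this zero}
\begin{equation}\label{gap}
\Delta_L(\alpha,\beta)=\re p+\frac{\varrho-a^--b^-}{2}-\frac{I_0}{4}.
\end{equation}

We begin by constructing a solution of \eqref{B1}. For $C>0$ the polynomial $P_C$ is positive on the
negative axis. Hence its roots have square roots $p_1,\dots,p_{L+2}$ which have positive real part or
are zero. They are symmetric under conjugation, so $\prod_jp_j=|ab|$. Among them are $p$, $\bar p$ and,
if $ab<0$, also $\varrho$. We reverse the signs of these two or three numbers, and call the resulting
list $\eta_j$. Then $Q_C(y)=\prod_j(y+\eta_j)$ satisfies \eqref{B1}.

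Let us apply the elementary integrals
\begin{equation}\label{ints}
\int_0^\infty\log\frac{\xi^2+r^2}{\xi^2}\,d\xi=\pi r,\qquad
\int_0^\infty\frac{\log(\xi^2+r^2)}{1+\xi^2}\,d\xi=\pi\log(1+r),
\end{equation}
valid for $\re r>0$ and for $r=0$, to the factors of $1+C\omega(\xi)=P_C(-\xi^2)/P_0(-\xi^2)$. We get
\[
\sum_jp_j=L+|a|+|b|+I_0,\qquad \prod_j(1+p_j)=2^L(1+|a|)(1+|b|)\,e^{I_1}.
\]
After the sign reversals these relations say that $Q_C(1)=2^L(1+a)(1+b)e^{G(C)}$, and that $-E(Q_C)$
is the right-hand side of \eqref{gap}. In particular, \eqref{B2} is equivalent to $G(C)=0$.

Now we locate the zero. By Section~\ref{s4} and the monotonicity of $I_1$ and $\varrho$, the function
$G$ increases strictly to $+\infty$. If $s_*=1$, then $G\to-\infty$ as $C\to C_*$. Otherwise
$m<s_*<1$, and we put $p_*=\sqrt{s_*}=\tanh\vt_*$. Dropping the factors $(1-s_*)^L$ and
$(1+\xi^2)^{-L}$, we obtain
\[
1+C_*\omega(\xi)\le1+\frac{(s_*-a^2)(s_*-b^2)\,\xi^2}{s_*(a^2+\xi^2)(b^2+\xi^2)}
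=\frac{(\xi^2+s_*)(\xi^2+a^2b^2/s_*)}{(\xi^2+a^2)(\xi^2+b^2)} .
\]
By \eqref{ints}, at $C=C_*$ we have
\[
I_1\le I_0\le p_*+|ab|/p_*-|a|-|b|\le p_*-|a|\le\vt_*-\ath|a| .
\]
Therefore $G(C_*)\le-(\vt_*-\ath|a|)-2(\vt_*-\ath|b|)<0$, and $G$ has a unique zero $\hat C$.

The number $\hat E=E(Q_{\hat C})$ is continuous in $(\alpha,\beta)$. Indeed, take $C$ in a small closed
interval around $\hat C$. The point $s$ is a simple root of $P_C$, so it moves continuously with $a$
and $b$. It stays on $\Gamma$, since $\Theta(s)\in2\pi\mathbb Z$. Hence $G$ and $E(Q_C)$ are jointly
continuous, and the opposite signs of $G$ at the ends of the interval persist. By Section~\ref{s3} and
this continuity, $\hat E$ is an eigenvalue of $M$ on the whole square $(0,1]^2$.

Consider the set of $(\alpha,\beta)$ where $\hat E=-\Delta_L$. It is closed in the square, since both
functions are continuous. It is also open: by Section~\ref{s2}, for parameters near a point of this
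set, $M$ has only one eigenvalue in a small disc around $-\Delta_L$. The square is connected, so to
prove \eqref{gap} it suffices to find one point of this set.

We take $\alpha=\beta=\epsilon\to0$ with $L$ fixed, and write $M=M_0+\epsilon M_1$. The closed chain
$M_0$ has $L+1$ absorbing states, in which $n$ particles are packed to the right, and all its other
states are transient. Its eigenvalue $0$ is therefore semisimple of multiplicity $L+1$. The spectral
projection $\Pi$ evaluates a function at the packed state with the same $n$. Hence $\Pi M_1\Pi$
generates the walk on $\{0,\dots,L\}$ with unit rates between neighbours. Its eigenvalues are
$-2+2\cos\frac{\pi j}{L+1}$, $0\le j\le L$. First-order perturbation theory \cite[Ch.~II, \S2.3]{Kato}
gives
\begin{equation}\label{pert}
\Delta_L(\epsilon,\epsilon)=\chi_0\,\epsilon+o(\epsilon),\qquad \chi_0=2-2\cos\frac{\pi}{L+1},
\end{equation}
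and shows that for small $\epsilon$ no other eigenvalue equals $-\chi_0\epsilon+o(\epsilon)$.

To compute $\hat E$ in this limit, put $h=1-a^2=4\epsilon(1-\epsilon)$, $s=1-h\zeta$ and
$C=\chi h^{L+2}$. The equation $P_C(s)=0$ becomes
\begin{equation}\label{zeta}
\zeta^L(\zeta-1)^2=\chi\,(1-h\zeta).
\end{equation}
Its roots $\zeta_j$ have sum $2$, and $p_j=1-2\epsilon\zeta_j+O(\epsilon^2)$. For $h=0$ and
$\chi=\chi_0$ it has the simple root $\zeta_0=e^{-\ii\pi/(L+1)}$. Let $\zeta$ be the continuation of
this root to nearby $(h,\chi)$. As $(h,\chi)\to(0,\chi_0)$, we have $\varphi\to\pi/(L+1)$,
$2\delta_a+\varphi\to\pi$ and $\delta_0\to0$. So $\Theta\to0$, and this root is the one on $\Gamma$.
From the definition of $Q_C$ we find
\[
G=\log|\zeta|^2+O(\epsilon),\qquad E(Q_C)=-2\epsilon\,(1-\re\zeta)+O(\epsilon^2).
\]
At $h=0$ and $\zeta=\zeta_0$, the derivative $d\log\chi/d\log\zeta=L+2\zeta/(\zeta-1)$ has real part
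$L+1$. Hence $\log|\zeta|$ changes sign at $\chi_0$, and the zero of $G$ satisfies $\chi\to\chi_0$.
Thus $\hat E=-\chi_0\epsilon+o(\epsilon)$. By \eqref{pert}, $\hat E=-\Delta_L$ for small $\epsilon$,
and \eqref{gap} is proved.

\section{Low- and high-density phases}\label{s6}

Formula \eqref{gap} is symmetric in $\alpha$ and $\beta$. So in this section we assume
$\alpha<\frac12$ and $\alpha\le\beta\le1$, and define
\begin{equation}
A=\frac{1-\alpha}{\alpha},\qquad B=\frac{1-\beta}{\beta},\qquad
\beta_c=\frac1{1+A^{-1/3}},\qquad Z=\max\big(\sqrt{AB},\,A^{1/3}\big).
\end{equation}
Let $v_c$ be the unique solution of $2|\cos v|\,e^{3v\cot v}=1$ in $(\pi,\frac{3\pi}2)$.
\emph{We claim that, as $L\to\infty$,}
\begin{equation}\label{LD}
\begin{gathered}
\Delta_L=\alpha+\min(\beta,\beta_c)-\frac2{1+Z}+\frac{\Lambda+o(1)}{(Z-Z^{-1})\,L^2},\\
\Lambda=\begin{cases}\pi^2,&\beta<\beta_c,\\ v_c^2\,(1-3\cot^2v_c),&\beta=\beta_c,\\
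4\pi^2,&\beta>\beta_c.\end{cases}
\end{gathered}
\end{equation}
For $\beta\ne\beta_c$ these are the formulas predicted in \cite{dGE05,dGE06}. In particular, the limit
does not depend on $\beta$ for $\beta\ge\beta_c$. On the coexistence line $\alpha=\beta$ the constant
term vanishes, and
\begin{equation}
\Delta_L\sim\frac{\pi^2\alpha(1-\alpha)}{(1-2\alpha)\,L^2}.
\end{equation}

For the proof, put
\[
\theta_a=\ath|a|,\quad\theta_b=\ath b\in[-\theta_a,+\infty],\quad
\vt_\infty=\max\Big(\frac{\theta_a-\theta_b}2,\frac{\theta_a}3\Big),\quad \mu=\tanh\vt_\infty .
\]
Then $Z=e^{2\vt_\infty}$, and $\beta=\beta_c$ corresponds to $\theta_b=\theta_a/3$. The constant term
of \eqref{LD} is $\Delta_\infty=\mu+\frac12(a+\min(b,\mu))$, and $1/(Z-Z^{-1})=(1-\mu^2)/4\mu$.

We parametrise $\Gamma$ by $\vt$, whose range contains $(0,\theta_a]$ by Section~\ref{s4}. Both $C$ and
$G$ decrease with $\vt$. From $1-s=\cosh^{-2}(\vt+\ii\kappa)$ we get
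$\tan\frac\varphi2=\tanh\vt\,\tan\kappa$. Together with \eqref{phib}, this gives
\begin{equation}\label{apr}
\kappa=O(L^{-1}),\qquad 2L\kappa\tanh\vt=\delta_a+\delta_b+o(1),\qquad C=O(\cosh^{-2L}\vt),
\end{equation}
uniformly for $\vt$ in compact subsets of $(0,\infty)$. Since $\omega\le a^{-2}(1+\xi^2)^{-1}$, we have
$0\le I_1\le I_0\le C/2a^2$. Both integrals are thus exponentially small in $L$. We write $\simeq$ for
equality up to exponentially small terms, and introduce real $u$ and $v$ by
\begin{equation}\label{uv}
\vt+\ii\kappa=\vt_\infty+\frac{u+\ii v}{2\mu L}.
\end{equation}

First, let $\beta<\beta_c$. If $b\le0$, then $G=I_1+4(\vt_\infty-\vt)$. If $b>0$, then
$\theta_b<\vt_\infty<\theta_a$, and \eqref{rho} gives $b^2-\varrho^2=O(C\cosh^{2L}\theta_b)$. So for
$\vt$ near $\vt_\infty$ we have $\varrho\simeq b$ and $G\simeq4(\vt_\infty-\vt)$. In both cases the
zero of $G$ has $\vt\simeq\vt_\infty$, and \eqref{gap} becomes
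\[
\Delta_L\simeq\re\tanh(\vt_\infty+\ii\kappa)+\frac{a+b}2
=\Delta_\infty+\frac{1-\mu^2}{4\mu}\,\frac{v^2}{L^2}+O(L^{-4}).
\]
If $\alpha<\beta$, then $|b|<\mu<|a|$, so $\delta_a\to\pi$ and $\delta_b\to0$. If $\alpha=\beta$, then
$\mu=|a|$, and \eqref{key} bounds $L|s-a^2|$ away from zero. As $u\simeq0$, the number $v$ is bounded
away from zero, and $\delta_a=\delta_b\to\pi/2$. In either case \eqref{apr} gives $v\to\pi$, as
required.

Now let $\beta\ge\beta_c$, so that $b>0$ and $\theta_a=3\vt_\infty$. Writing
$\ath\varrho=\vt_\infty-u'/(2\mu L)$, we have $\mu L\,G\simeq u'-2u$. Suppose that $u$ stays bounded at
the zero of $G$, as we verify below. In the Taylor expansion of \eqref{gap} the first-order terms then
cancel, because $u'\simeq2u$. Using $\tanh''\vt_\infty=-2\mu(1-\mu^2)$, we obtain
\begin{equation}\label{second}
\Delta_L=\Delta_\infty+\frac{1-\mu^2}{4\mu}\,\frac{v^2-3u^2}{L^2}+O(L^{-3}).
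\end{equation}

If $\beta>\beta_c$, then $\mu<\min(|a|,b)$. Near $\vt_\infty$ the function
$\log\psi(\tanh^2\theta)$ is $-2L\log\cosh\theta$ plus a real-analytic function independent of $L$. Its
real part changes by $O(L\kappa^2)=O(L^{-1})$ between $\vt$ and $\vt+\ii\kappa$, while its derivative
on the real axis is negative and of exact order $L$. Hence \eqref{rho} gives
$\ath\varrho=\vt+O(L^{-2})$, and $G=6(\vt_\infty-\vt)+O(L^{-2})$. So $u\to0$ at the zero of $G$. Also
$\delta_a,\delta_b\to\pi$, so $v\to2\pi$, and \eqref{second} gives $\Lambda=4\pi^2$.

If $\beta=\beta_c$, then $\mu=b$. Consider points of $\Gamma$ for which $u$ has a finite limit, and
denote limits by the same letters. We have $\delta_a\to\pi$ and $s-b^2\sim(1-\mu^2)(u+\ii v)/L$. By
\eqref{apr}, the limit of $v$ satisfies $v=\pi+\arg(u+\ii v)$. That is, it is the unique solution of
\[
v\cot v=u,\qquad \pi<v<2\pi .
\]
At $\theta=\vt_\infty+Y/(2\mu L)$ with $Y$ bounded, $\psi(\tanh^2\theta)$ equals $-Ye^{-Y}(1+o(1))$
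times a positive factor independent of $Y$. So \eqref{rho} shows that $u'$ tends to the positive
solution of
\[
u'e^{u'}=|u+\ii v|\,e^{-u}.
\]
The limit $u'-2u$ of $\mu LG$ is positive for $u\le0$. For $u>0$ we have $\pi<v<\frac{3\pi}2$ and
$u/|u+\ii v|=|\cos v|$, so this limit has the sign of $1-2|\cos v|\,e^{3v\cot v}$. The last expression
decreases strictly from $1$ to $-\infty$ as $u$ increases. Therefore $(u,v)\to(v_c\cot v_c,v_c)$ at the
zero of $G$, and \eqref{second} completes the proof of \eqref{LD}.

\section{Maximal current phase}\label{s7}

Now let $\alpha,\beta\ge\frac12$, and let $k\in\{0,1,2\}$ be the number of these two rates which equal
$\frac12$. Thus $k=0$ is the maximal current phase, $k=1$ its boundary and $k=2$ the triple point. We
define $\sigma=\sigma(\chi)$ by
\begin{equation}\label{sigma}
\sigma+(1-k)\log\sigma=-\log\chi+(2-k)\pi\ii,\qquad \im\sigma>0,
\end{equation}
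with principal branches here and below. The imaginary part of \eqref{sigma} says that $\sigma$ lies on
the curve
\[
\begin{array}{lll}
\sigma=-v\cot v+\ii v,&\pi<v<2\pi,&\text{if }k=0,\\
\im\sigma=\pi,&&\text{if }k=1,\\
\sigma=v\cot v+\ii v,&0<v<\pi,&\text{if }k=2.
\end{array}
\]
The left-hand side of \eqref{sigma} has no critical points in the upper half-plane. So $\chi$ is a
coordinate on this curve, and it increases as $\re\sigma$ decreases. Its range is $(0,\infty)$ for
$k=0,1$ and $(e^{-1},\infty)$ for $k=2$. We also put
\begin{equation}
J_j(\chi)=\frac1\pi\int_0^\infty\xi^j\log\big(1+\chi\,\xi^{2-2k}e^{-\xi^2}\big)\,d\xi .
\end{equation}
\emph{We claim that the equation $J_0(\chi)=4\re\sqrt{\sigma(\chi)}$ has a unique solution, and that
at this solution}
\begin{equation}\label{MC}
\lim_{L\to\infty}L^{3/2}\Delta_L=\gamma_k,\qquad
\gamma_k=-\tfrac13\re\sigma^{3/2}-\tfrac14J_2(\chi)>0 .
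\end{equation}
In particular, the limit depends on the rates only through $k$. A rough numerical evaluation, which is
not part of the proof, gives $\gamma_0\approx3.58$, $\gamma_1\approx2.8$ and $\gamma_2\approx1.8$. The
first value agrees with the constant $3.578$ of \cite{dGE05,GP20}.

To prove the claim, let $N_L$ be $L^{1-k}$ times the product of the non-zero numbers among $a^2$ and
$b^2$, and put $C=\chi N_L$. Locally uniformly in the upper half-plane,
\[
\frac{\psi(\sigma/L)}{N_L}\to\frac{(-\sigma)^ke^{-\sigma}}{\sigma},\qquad
\Theta(\sigma/L)\to(2-k)\pi+(k-1)\arg\sigma-\im\sigma .
\]
By Hurwitz's theorem, $\psi=C$ has a root $s$ with $Ls\to\sigma(\chi)$. For this root $\Theta(s)$ lies
in $2\pi\mathbb Z$ and tends to zero. So for large $L$ it is the root on $\Gamma$, and
$\sqrt L\,p\to\sqrt{\sigma(\chi)}$.

Further, $C\omega(\xi/\sqrt L)$ tends to $\chi\xi^{2-2k}e^{-\xi^2}$, and for $L\ge4$ it is at most
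$\chi\xi^{2-2k}(1+\xi^2/4)^{-4}$. Dominated convergence gives $\sqrt L\,I_1\to J_0$ and
$L^{3/2}(I_0-I_1)\to J_2$. All these limits are locally uniform in $\chi$. Since $a^-=b^-=\varrho=0$,
\begin{equation}\label{Ginf}
\sqrt L\,G\to J_0(\chi)-4\re\sqrt{\sigma(\chi)} .
\end{equation}
Here $J_0$ increases strictly to $+\infty$. The function $\re\sqrt\sigma$ is non-increasing, being the
limit of $\sqrt L\,\vt$. In Appendix~\ref{A} we exhibit a point where the right-hand side of
\eqref{Ginf} is negative. It therefore has a unique zero, and $\hat C/N_L$ converges to this zero.

At $\hat C$ we have $4\vt=I_1$, so \eqref{gap} can be written as
\[
\Delta_L=\re(p-\ath p)-\tfrac14(I_0-I_1).
\]
As $p-\ath p=-p^3/3+O(p^5)$, we arrive at the limit \eqref{MC}. Its positivity is proved in
Appendix~\ref{A}.

\section{Conclusion}

We have found the spectral gap of the open TASEP for every size, and its asymptotics at every point of
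the phase diagram $0<\alpha,\beta\le1$. One pattern of Bethe roots serves all phases. A conjugate pair
is reflected into the left half-plane, together with the real root $\varrho$ when $ab<0$. This also
explains the dynamical transition. For $\frac12<\beta<\beta_c$ the root $\varrho$ is pinned at $b$,
while for $\beta>\beta_c$ it follows the conjugate pair. Three roots then share $\theta_a$ equally,
which produces the cube root in $\beta_c$.

We have not treated rates larger than $1$, or rates which depend on $L$, although \eqref{gap} applies to
the latter whenever they lie in $(0,1]$. The main remaining question is the partially asymmetric
process, for which predictions were made in \cite{dGE06}. The monotonicity argument is still available
there. However, the Bethe roots no longer lie on the level sets of one explicit rational function, and
we do not have a substitute for Section~\ref{s4}.

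\appendix
\section{Positivity of the constants in (\ref{MC})}\label{A}

Put $R=-\re\sigma$ and $x=\re\sqrt\sigma$. Then $x^2=(|\sigma|-R)/2$ and $\chi=|\sigma|^{k-1}e^R$. We
first check that $J_0<4x$ at one point of each curve.
\begin{itemize}
\item For $k=0$ take $R=4$. Then $|\sigma|>5$, $x>0.7$ and $\chi<11$. From $\log(1+t)\le t$ we get
$J_0\le\chi/(4\sqrt\pi)<1.6$.
\item For $k=1$ take $R=2$. Then $x>0.9$, and in the same way $J_0\le e^2/(2\sqrt\pi)<2.1$.
\item For $k=2$ take $R=2$. Then $2.25<\im\sigma<2.3$, so $3<|\sigma|<3.1$, $x>0.7$ and $\chi<23$.
Using $e^{-\xi^2}\le(1+\xi^2)^{-1}$ and \eqref{ints}, we get
$J_0\le(1+2\sqrt\chi)^{1/2}-1<2.3$.
\end{itemize}
Hence at the zero of \eqref{Ginf} we have $R>4$ if $k=0$, and $R>2$ if $k=1,2$.

At this zero $x=J_0/4$, and $-\frac13\re\sigma^{3/2}=x(R+\frac23x^2)$. Therefore
\[
4\pi\gamma_k>\int_0^\infty(R-\xi^2)\,\ell(\xi)\,d\xi=S_+-S_-,\qquad
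\ell(\xi)=\log\Big(1+\big(\xi^2/|\sigma|\big)^{1-k}e^{R-\xi^2}\Big),
\]
where $S_+$ and $-S_-$ are the contributions of $\xi^2<R$ and $\xi^2>R$. Substituting $\xi^2=R+t$ gives
\[
S_-\le\frac12\int_0^\infty t\,e^{-t}\Big(\frac{R+t}{|\sigma|}\Big)^{1-k}\frac{dt}{\sqrt{R+t}} .
\]

For $k=1,2$ we have $R\le|\sigma|<2R$, so $S_-\le R^{-1/2}<1$. For $\xi^2<R$ we have $\ell\ge R-\xi^2$,
so $S_+\ge\frac8{15}R^{5/2}>3$.

For $k=0$ we use $\sqrt{R+t}/|\sigma|\le R^{-1/2}(1+t/(2R))$, which gives
$S_-\le(1+R^{-1})/(2\sqrt R)<\frac13$. Since $\im\sigma<\frac{3\pi}2$, we have $R/|\sigma|>0.6$. For
$1\le\xi\le2$ we have $\xi^2e^{-\xi^2}\ge R\,e^{-R}$, and so $\ell>\log1.6$. Thus
$S_+>\frac53\log1.6>\frac23$. In all cases $\gamma_k>0$.

\section{An explicit example}

For $L=2$ and $\alpha=\beta=1$, the eigenvalues of \eqref{M} are $0$, $-1$ and $-2\pm\ii$. The zero of
\eqref{G} is $\hat C=256$, with $p=\sqrt2+\ii\,(1+2\sqrt2)^{1/2}$ and
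\[
Q_{\hat C}(y)=\big(y^2+2\sqrt2\,y+3-2\sqrt2\big)\big(y^2-2\sqrt2\,y+3+2\sqrt2\big)=y^4-2y^2+16y+1 .
\]
The second factor contains the reflected pair. Formula \eqref{E} gives $E=-1$, in agreement with
$\Delta_2=1$.

\end{document}
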